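\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}
\title[The exponent $1/3$ in every dimension]{The Nash--Kuiper theorem up to the exponent $1/3$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every short immersion of a compact $n$-dimensional Riemannian manifold into $\R^{n+1}$ is a uniform limit of $C^{1,\theta}$ isometric immersions for every $\theta<1/3$, and likewise for embeddings. The best exponent available before was $1/(2n-1)$. The proof is an induction on the rank of the distribution along which the metric defect is corrected. Most of the oscillations it produces are absorbed into an auxiliary one-form instead of being added to the immersion.
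\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge2$, and let $e$ denote the Euclidean metric. A $C^1$ immersion $u:M\to\R^{n+1}$ is \emph{isometric} if $u^\sharp e=g$, and \emph{short} if $u^\sharp e\le g$. Nash \cite{Nash} and Kuiper \cite{Kuiper} proved that every short immersion is a uniform limit of isometric immersions of class $C^1$. This fails in the class $C^2$, and it is a long-standing problem to find the exponents $\theta$ for which it holds in $C^{1,\theta}$. Two thresholds have been proposed: $1/3$, by analogy with Onsager's conjecture (see \cite{Isett,CHI}), and $1/2$ (see \cite{Gromov,DI}).

\textbf{Known results in codimension one.} Borisov showed that positively curved surfaces are rigid for $\theta>2/3$, and he announced flexibility on a ball for $\theta<1/(1+n+n^2)$. Proofs of both statements are in \cite{CDS}. The exponent was raised to $1/5$ for $n=2$ in \cite{DIS}, and these flexibility results were extended to compact manifolds in \cite{CS}. Cao, Hirsch and Inauen \cite{CHI} then obtained $\theta<1/(1+n^2-n)$, and Inauen \cite{In} obtained
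\[
\theta<\frac1{2n-1}.
\]
The latter is listed as the best known exponent in the recent paper \cite{IL}. Thus $1/3$ had been reached only for surfaces, and all known exponents tend to zero as $n\to\infty$.

\textbf{Higher codimension.} Additional normal directions allow larger exponents. We refer to \cite{Kallen,Lew,LL} and to the tables in \cite{IL}.

\textbf{Main result.} We show that there is no loss with the dimension.

\begin{theorem}\label{t:main}
Let $M$ be a smooth compact manifold of dimension $n\ge 2$, with or without boundary, and let $g$ be a Riemannian metric on $M$ of class $C^{0,\beta}$, $0<\beta\le1$. Let $\underline u\in C^1(M,\R^{n+1})$ be a short immersion, let $\varepsilon>0$, and let
\[
0<\theta<\min\Big\{\frac13,\frac\beta2\Big\}.
\]
Then there is an isometric immersion $u\in C^{1,\theta}(M,\R^{n+1})$ with $\|u-\underline u\|_0<\varepsilon$. If $\underline u$ is an embedding, then $u$ can be chosen to be an embedding.
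\end{theorem}

\begin{remark}
For $\beta\ge2/3$ every $\theta<1/3$ is allowed. Taking $M=\bar\Omega\subset\R^n$ and $g\in C^2$, this improves \cite[Theorem 1.1]{In} for all $n\ge3$. We do not decide whether $1/3$ is the true threshold. That question remains open even for $n=2$.
\end{remark}

The next two subsections are heuristic and are not used in the proofs.

\subsection{The model problem}
Suppose that an immersion has second fundamental form $\delta^{1/2}h$. If we add a normal perturbation $\delta^{1/2}\psi$ and a tangential perturbation $\delta w$, its metric changes to leading order by $\delta Q_h(\psi,w)$, where
\begin{equation}\label{e:Q}
Q_h(\psi,w)=\nabla\psi\otimes\nabla\psi-2\psi h+2\sym\nabla w .
\end{equation}
This reduction underlies \cite{CHI} and is made systematic by Inauen and Lewicka \cite{IL}. A \emph{stage} that divides the metric defect by $\kappa$ and multiplies the second derivatives by $\kappa^c$ leads to the range $\theta<1/(1+2c)$.

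The iterated integration by parts of \cite{CHI} removes one row of the defect almost for free. In \cite{In} the rows are removed in turn, and each of the $n-1$ transitions costs a factor $\kappa$, so $c=n-1$. We need $c$ arbitrarily close to $1$.

\subsection{Novelties}
We measure everything in a moving coframe $\omega$ in which the defect is close to $\sum_k\omega_k^2$, and we let $\nu$ be the frequency in that coframe. In these units, $c=1$ means that the defect decays like $\nu^{-1/2}$. A single row can be made to decay like $\nu^{-1}$. The proof combines three ideas.

First, a function $\psi$ need not be added to the immersion. Modulo symmetric gradients, $\omega_2^2+Q_{\sym\nabla\omega_2}(\psi,w)$ equals $(\omega_2+\nabla\psi)^2$. So $\psi$ can be absorbed into the form $\omega_2$, where it does not interact with the second fundamental form.

Second, we correct the defect along a distribution of rank $m$ and argue by induction on $m$. The actual perturbation removes the row of $\omega_1$ at the rate $\nu^{-1}$. At the same time, the induction hypothesis corrects the other $m-1$ directions at the rate $\nu^{-1/2}$, and its oscillations are absorbed into $\omega_2$. After many steps $\omega_1$ and $\omega_2$ exchange roles. On average every direction then decays like $\nu^{-1/2}$. The induction closes because the frequency transversal to the distribution grows only like $\nu^{1/2}$. To achieve this we discard the transversal part of $\nabla\psi$, so our forms are not closed and our phases are only local.

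Third, the two processes create errors for each other, and we control them by a delay. The correction of rank $m-1$ leaves errors in the first row, of a small relative size $t$. Removing these creates errors of size $t^2$ in the other directions, which oscillate too fast in the first direction by a factor of about $t^{-2}$. We set them aside until the allowed frequency has grown by that factor. In the meantime the defect shrinks by about $t^2$, so they have just the size that can still be corrected.

The basic step, Proposition \ref{p:step}, is a localized form of the construction in \cite{CHI}. It uses the integration by parts introduced there and the absorption argument of K\"all\'en \cite{Kallen}. The localization uses H\"ormander's slowly varying metrics \cite[\S1.4]{Hor}. Maps that are isometric only along a distribution were studied in the class $C^1$ by Datta \cite{Datta}, following Gromov.

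\subsection{Structure of the paper}
Section \ref{s:prelim} introduces the symbol classes, and Section \ref{s:step} removes one row. Section \ref{s:stage} contains the induction on the rank and the resulting stage for immersions. Theorem \ref{t:main} is proved in Section \ref{s:proof}. The appendix recalls the mollification and interpolation estimates.

\subsection{Notation}
For one-forms we write $\alpha^2=\alpha\otimes\alpha$ and $\alpha\odot\gamma=\alpha\otimes\gamma+\gamma\otimes\alpha$. Throughout, $0<\eta\le1/10$ is fixed, $\kappa$ is a large parameter, and
\[
\sigma=\kappa^{-\eta},\qquad \Lambda=\kappa^2\sigma^{-7}.
\]
We write $a\lesssim b$ for $a\le Cb$ with $C$ independent of $\kappa$.

Up to Corollary \ref{c:flat}, all fields are smooth on an open set $U\subset\R^d$, $\nabla$ is the flat derivative, and statements are asserted for all sufficiently large $\kappa$. The threshold for $\kappa$ and the constants in a conclusion may depend on $d$, on $\eta$, on the integers fixed in the statement and on the constants in its hypotheses. They depend on nothing else. \emph{Exponents of $\kappa$ never depend on the constants in the hypotheses.}

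\section{Preliminaries: symbol classes and localization}\label{s:prelim}

\subsection{Scales}
A \emph{coframe} $\omega=(\omega_1,\dots,\omega_d)$ is a pointwise basis of one-forms on $U$. We denote the dual frame by $X_1,\dots,X_d$. The metric $\sum_k\omega_k^2$ induces a norm $|\cdot|_\omega$ on all tensors. A \emph{scale} is a pair $(\omega,\nu)$ with $\nu>0$. For a tensor field $Z$ and a number $a>0$ we write
\[
Z\in aS(\omega,\nu)\quad\text{if}\quad |\nabla^sZ|_\omega\le C_s\,a\,\nu^s\ \text{ on $U$ for all }s\ge0,
\]
with $C_s$ independent of $\kappa$. By the Leibniz rule, $S(\omega,\nu)$ is closed under sums, tensor products, contractions and $\nu^{-1}\nabla$.

We write $\omega\lesssim a\omega'$ if $|\omega_k|_{\omega'}\lesssim a$ for all $k$. In that case each covariant slot costs a factor $a$ when we pass from $|\cdot|_\omega$ to $|\cdot|_{\omega'}$. Hence, for covariant tensors of rank $r$,
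\begin{equation}\label{e:change}
\omega\lesssim a\omega',\quad a\nu\le\nu'\quad\Longrightarrow\quad S(\omega,\nu)\subset a^rS(\omega',\nu').
\end{equation}
We write $(\omega,\nu)\prec(\omega',\nu')$ if $\nu\le\nu'$ and $\omega\lesssim(\nu'/\nu)^{1/2}\omega'$. This relation is transitive, and by \eqref{e:change} it implies
\begin{equation}\label{e:mono}
\begin{aligned}
S(\omega,\nu)&\subset S(\omega',\nu')&&\text{for functions},\\
\nu S(\omega,\nu)&\subset\nu'S(\omega',\nu')&&\text{for covariant two-tensors}.
\end{aligned}
\end{equation}

A scale is \emph{admissible} if the metric $\sum_k\omega_k^2$ is complete on $U$ and $\nabla\omega_k\in\nu S(\omega,\nu)$ for all $k$. Then $\omega_k\in S(\omega,\nu)$, and differentiating $\omega_k(X_l)=\delta_{kl}$ gives $X_k\in S(\omega,\nu)$. So a tensor belongs to $aS(\omega,\nu)$ if and only if its components in the coframe do. For fixed $\kappa$, every coframe constructed below is uniformly equivalent to the given one. Completeness is therefore inherited, and we will not mention it again.

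\subsection{Localization}
Set $B(x,r)=\{y\in\R^d:\nu|y-x|_{\omega(x)}<r\}$.

\begin{lemma}\label{l:partition}
Let $(\omega,\nu)$ be admissible. There are constants $N_0=N_0(d)$ and $C_0$ such that, for every sufficiently small fixed $r$, there are a locally finite cover of $U$ by ellipsoids $B_j=B(x_j,r)\subset U$, colours $c_j\in\{1,\dots,N_0\}$ and functions $\chi_j\in C_c^\infty(B_j)$ with the following properties.
\begin{enumerate}[(i)]
\item Distinct ellipsoids that intersect have different colours.
\item $\sum_j\chi_j^2=1$, and $\chi_j\in S(\omega,\nu)$ uniformly in $j$.
\item $|\omega_k(x_j)-\omega_k|_\omega\le C_0r$ on $B_j$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in B(x,r)$. Along the segment from $x$ to $y$, the quantity $q=\nu|y-x|_\omega$ satisfies $|q'|\lesssim q^2$. For small $r$ it therefore stays below $2r$. The segment thus has bounded length, and by completeness it cannot leave $U$. Gronwall's inequality gives (iii). In particular, for small $r$ the norms at any two points of $B(x,10r)$ agree up to a factor $11/10$.

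Choose a maximal family of points $x_j$ for which the sets $B(x_j,r/8)$ are disjoint. Then the sets $B(x_j,r/2)$ cover $U$. Comparing volumes shows that each $B_j$ meets fewer than $N_0(d)$ others, so a greedy colouring gives (i). Finally, take rescaled bump functions $\varphi_j\in C_c^\infty(B_j)$ equal to $1$ on $B(x_j,r/2)$, and set $\chi_j=\varphi_j(\sum_i\varphi_i^2)^{-1/2}$.
\end{proof}

\subsection{Two identities}
To include one-sided immersions, we allow $\psi$ and $h$ in \eqref{e:Q} to take values in a real line bundle $\mathcal L\to U$ with a metric. Local unit sections of $\mathcal L$ are unique up to sign. Sections can therefore be differentiated like functions, and the product of two sections is a function. Thus $Q_h(\psi,w)$ is an ordinary symmetric tensor for every one-form $w$. On a first reading $\mathcal L$ may be taken trivial.

The product rule gives
\begin{equation}\label{e:compose}
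Q_h(v,W)+Q_{h+\nabla^2v}(\phi,w)=Q_h(v+\phi,\,W+w-\phi\nabla v),
\end{equation}
and, for a one-form $\alpha$ and a real function $\psi$,
\begin{equation}\label{e:absorb}
\alpha^2+Q_{\sym\nabla\alpha}(\psi,w)=(\alpha+\nabla\psi)^2+2\sym\nabla(w-\psi\alpha).
\end{equation}

\section{Step perturbation}\label{s:step}

The following proposition removes the first row of the defect to any prescribed order. The frequency increases only by the factor $\sigma^{-1}$.

\begin{proposition}[Step]\label{p:step}
Let $J\in\N$ and let $(\omega,\nu)$ be admissible. Let $E\in\sigma S(\omega,\nu)$ and $h\in\nu S(\omega,\nu)$ be symmetric two-tensors. Then there are $\psi,w\in\sigma\nu^{-1}S(\omega,\nu/\sigma)$ such that
\[
\omega_1^2+E=Q_h(\psi,w)+F+R,
\]
where $F$ and $R$ are symmetric and
\[
F\in S(\omega,\nu/\sigma),\qquad F(X_1,\cdot)=0,\qquad R\in\sigma^JS(\omega,\nu/\sigma).
\]
\end{proposition}

\begin{proof}
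Write $S=S(\omega,\nu)$ and $X=X_1$.

\textbf{Step 1: Local phases.} The vectors $z_1=e_1-e_2-\dots-e_d$ and $z_l=e_1+e_l$, $2\le l\le d$, form a basis of $\R^d$ with mean $e_1$. Apply Lemma \ref{l:partition}, and define constant covectors and integers by
\[
\xi_{jl}=\sum_k(z_l)_k\,\omega_k(x_j),\qquad p_{jl}=dc_j+l .
\]
On $B_j$ we have $\xi_{jl}\in S$ and $\xi_{jl}(X)=1+O(r)$. The components of $\xi_{jl}(X)\xi_{jl}$ in the coframe are $z_l+O(r)$. We fix $r$ so small that the following two facts hold. First,
\begin{equation}\label{e:nonres}
|p_{jl}\xi_{jl}(X)-p_{jl}|\le\tfrac14\quad\text{on }B_j.
\end{equation}
Second, every one-form $f$ decomposes on $B_j$ as
\[
f=\sum_lL_{jl}(f)\,\xi_{jl}(X)\,\xi_{jl},
\]
where $L_{jl}$ is pointwise linear with coefficients in $S$, and $L_{jl}(\omega_1)\ge1/(2d)$.

For $f\in\omega_1+\sigma S$ put $a_{jl}=\chi_jL_{jl}(f)^{1/2}\in S$ and
\[
\psi=\sum_{j,l}\frac{\sqrt2\,\sigma}{\nu p_{jl}}\,a_{jl}\sin\Big(\frac\nu\sigma\,p_{jl}\,\xi_{jl}\cdot x\Big).
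\]
If $\mathcal L$ is not trivial, the terms with index $j$ are multiplied by a unit section over $B_j$. The sum has bounded overlap, so $\psi\in\sigma\nu^{-1}S(\omega,\nu/\sigma)$. Expanding, we find that $Q_h(\psi,0)$ is the sum of
\[
P=\sum_{j,l}a_{jl}^2\,\xi_{jl}^2+\sigma^2K(f),\qquad K(f)=\sum_{j,l}\frac{\nabla a_{jl}\otimes\nabla a_{jl}}{(\nu p_{jl})^2},
\]
and of the real parts of oscillating terms
\begin{equation}\label{e:osc}
He^{i\nu\xi\cdot x/\sigma},\qquad H\in S\ \text{ symmetric}.
\end{equation}
Here $\xi$ is $p_{jl}\xi_{jl}$, or $2p_{jl}\xi_{jl}$, or $p_{jl}\xi_{jl}\pm p_{j'l'}\xi_{j'l'}$ with $(j,l)\ne(j',l')$. The coefficient $H$ is supported in the corresponding $B_j$ or $B_j\cap B_{j'}$. In the last case $p_{jl}\ne p_{j'l'}$, by the colouring. So \eqref{e:nonres} gives $|\xi(X)|\ge1/2$ on the support of $H$ in all cases.

\textbf{Step 2: Choice of the amplitudes.} By construction,
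\[
P(X,\cdot)=f+\sigma^2K(f)(X,\cdot).
\]
For $f,f'\in\omega_1+\sigma S$ we have $K(f)\in S$. Moreover, $f-f'\in aS$ implies $K(f)-K(f')\in aS$, because the square roots are taken away from zero. Define
\[
f_0=\omega_1+E(X,\cdot),\qquad f_{i+1}=f_0-\sigma^2K(f_i)(X,\cdot).
\]
By induction, $f_i\in\omega_1+\sigma S$ and $f_{i+1}-f_i\in\sigma^{2i+2}S$. We take $f=f_J$ and obtain
\[
(\omega_1^2+E-P)(X,\cdot)=f_{J+1}-f_J\in\sigma^JS .
\]

\textbf{Step 3: Integration by parts.} For a term \eqref{e:osc} set
\[
\gamma=\frac{H(X,\cdot)}{\xi(X)}-\frac{H(X,X)}{2\xi(X)^2}\,\xi\ \in S .
\]
Then $(H-\xi\odot\gamma)(X,\cdot)=0$, and
\begin{align*}
He^{i\nu\xi\cdot x/\sigma}={}&2\sym\nabla\Big(\frac{\sigma}{i\nu}\,\gamma\,e^{i\nu\xi\cdot x/\sigma}\Big)+(H-\xi\odot\gamma)e^{i\nu\xi\cdot x/\sigma}\\
&-\frac{2\sigma}{i\nu}(\sym\nabla\gamma)\,e^{i\nu\xi\cdot x/\sigma}.
\end{align*}
The last term is again of the form \eqref{e:osc}, with coefficient in $\sigma S$ and no larger support. Apply this identity $J$ times to each oscillating term. Let $w$ be minus the real part of the sum of all one-forms that appear under $2\sym\nabla$. Then $w\in\sigma\nu^{-1}S(\omega,\nu/\sigma)$, and $Z=\omega_1^2+E-Q_h(\psi,w)$ satisfies
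\[
Z\in S(\omega,\nu/\sigma),\qquad Z(X,\cdot)\in\sigma^JS(\omega,\nu/\sigma).
\]
It remains to set $F=\sum_{k,l\ge2}Z(X_k,X_l)\,\omega_k\otimes\omega_l$ and $R=Z-F$.
\end{proof}

\section{Iterative proposition: Stage}\label{s:stage}

Given a coframe $\omega$ and $1\le m\le d$, define
\[
\Pi\xi=\sum_{k\le m}\xi(X_k)\,\omega_k,\qquad \Pi Z=\sum_{k,l\le m}Z(X_k,X_l)\,\omega_k\otimes\omega_l
\]
on one-forms and two-tensors. This projection depends only on the two subspaces $\spn(\omega_1,\dots,\omega_m)$ and $\spn(\omega_{m+1},\dots,\omega_d)$. We write $Z\equiv Z'$ if $\Pi Z=\Pi Z'$. This means that $Z$ and $Z'$ agree on the distribution $\bigcap_{k>m}\ker\omega_k$.

\begin{proposition}[Stage of rank $m$]\label{p:rank}
For $1\le m\le d$ and $0<\eta\le1/10$ there is $A=A(d,m,\eta)\ge1$ with the following property. Let $(\omega,\nu)$ be admissible, and let $E\in\sigma S(\omega,\nu)$ and $h\in\nu S(\omega,\nu)$ be symmetric. Set
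\[
\omega'=(\kappa^{-1/2}\omega_1,\dots,\kappa^{-1/2}\omega_m,\ \kappa^{-1}\omega_{m+1},\dots,\kappa^{-1}\omega_d),\qquad\nu'=\Lambda\nu .
\]
Then there are $\psi$ and $w$ such that
\begin{align}
&\Pi\Big(\sum_{k\le m}\omega_k^2+E-Q_h(\psi,w)\Big)\in\sigma^3S(\omega',\nu'),\label{e:rank1}\\
&|\nabla\psi|_\omega\lesssim1,\qquad\nabla^2\psi\in\nu'S(\omega',\nu'),\label{e:rank2}\\
&\psi,w\in\kappa^A\nu^{-1}S(\omega,\kappa^A\nu).\label{e:rank3}
\end{align}
\end{proposition}

The proof is by induction on $m$. The rough bound \eqref{e:rank3} controls the components of the error that \eqref{e:rank1} ignores. The value of $A$ will influence the length of the delay, but not the rates.

\subsection{Substages}
A substage removes the first row for a long time, while the rest of the defect is absorbed into the second form.

\begin{lemma}[Substage]\label{l:sub}
Let $2\le m\le d$, and assume Proposition \ref{p:rank} for the rank $m-1$. For each $\eta$ there is $B=B(d,m,\eta)$ such that the following holds for every $N\in\N$.

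Let $(\omega,\nu)$ be admissible, and let $E\in\sigma^3S(\omega,\nu)$ and $h\in\nu S(\omega,\nu)$ be symmetric. Then there is a one-form $\alpha\in\spn(\omega_2,\dots,\omega_m)$ with $|\alpha|_\omega\lesssim1$ such that
\begin{align*}
\omega^*&=(\kappa^{-N-1}\omega_1,\ \alpha,\ \kappa^{-N/2}\omega_3,\dots,\kappa^{-N/2}\omega_m,\ \kappa^{-N}\omega_{m+1},\dots,\kappa^{-N}\omega_d),\\
\nu^*&=\kappa^B\Lambda^N\nu
\end{align*}
is an admissible scale, and there are $v$, $W$ and a symmetric $E^*$ with
\begin{align}
&\sum_{k\le m}\omega_k^2+E\equiv Q_h(v,W)+\sum_{k\le m}(\omega_k^*)^2+E^*,\label{e:sub1}\\
&E^*\in\sigma^3S(\omega^*,\nu^*),\qquad h+\nabla^2v\in\nu^*S(\omega^*,\nu^*),\label{e:sub2}\\
&|\nabla v|_\omega\lesssim1,\qquad v,W\in\kappa^{B'}\nu^{-1}S(\omega,\kappa^{B'}\nu),\label{e:sub3}
\end{align}
where $B'=B'(d,m,\eta,N)$.
\end{lemma}

It is essential that $B$ does not depend on $N$. The implicit constants may depend on $N$.

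\begin{proof}
\textbf{Step 0: Parameters and induction hypotheses.} Let $A=A(d,m-1,\eta)$. Set
\begin{gather*}
T=\Big\lceil\frac{4A+2}{\eta}\Big\rceil,\qquad t=\kappa^{-(T+1)/2},\qquad\tau=\kappa^{-4A-1}t,\\
\nu_i=\Lambda^i\kappa^3\tau^{-2}\nu,\qquad\mu_i=\kappa^{4A}t^{-1}\nu_i,\qquad\rho_i=\kappa^{-i-1}\omega_1 .
\end{gather*}
The integer $T$ is the delay. Define $\nu^*=\nu_{N+T}$. This has the required form, with $\kappa^B=\kappa^3\tau^{-2}\Lambda^T$. Fix $J=J(d,m,\eta,N)$ such that $\sigma^J\nu^*/\nu\le\sigma^3$. Proposition \ref{p:step} will always be used with this $J$.

We will construct forms $\alpha_0=\omega_2,\alpha_1,\dots,\alpha_N$ in $\spn(\omega_2,\dots,\omega_m)$. They define the coframes
\begin{align*}
\omega^i&=(\tau\rho_i,\ \sigma\alpha_i,\ \kappa^{-i/2}\omega_3,\dots,\kappa^{-i/2}\omega_m,\ \kappa^{-i}\omega_{m+1},\dots,\kappa^{-i}\omega_d),\\
\tilde\omega^i&=(\rho_i,\ t\omega_2^i,\dots,t\omega_d^i).
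\end{align*}
The stage of rank $m-1$ will be applied in the scale $(\omega^i,\nu_i)$, and the step in the scale $(\tilde\omega^i,\mu_i)$. We have
\begin{equation}\label{e:two}
\omega^i\lesssim t^{-1}\tilde\omega^i,\qquad\tilde\omega^i\lesssim\tau^{-1}\omega^i .
\end{equation}
Also $\omega^0\lesssim\omega\lesssim\kappa\tau^{-1}\omega^0$ and $\omega\lesssim\kappa t^{-1}\tilde\omega^0$, so that
\begin{equation}\label{e:start}
(\omega,\kappa\nu)\prec(\omega^0,\nu_0),\qquad(\omega,\kappa\nu)\prec(\tilde\omega^0,\mu_0).
\end{equation}

Let $\Pi'$ be defined like $\Pi$, with the indices restricted to $2,\dots,m$. In all these coframes the line of the first form, the span of the forms $2,\dots,m$ and the span of the remaining forms are the same as for $\omega$. Hence $\Pi$ and $\Pi'$ do not depend on which coframe is used.

We prove by induction on $i=0,\dots,N$ that there are $\alpha_i,v_i,W_i,E_i$ with
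\begin{align}
&\nabla\alpha_i\in\nu_iS(\omega^i,\nu_i),\label{e:I1}\\
&h+\nabla^2v_i\in\mu_iS(\tilde\omega^i,\mu_i),\label{e:I2}\\
&E_0\in\sigma S(\omega^0,\nu_0),\qquad E_i\in\sigma^3S(\omega^i,\nu_i)\ \text{ if }i\ge1,\label{e:I3}\\
&\omega^{j+1}\lesssim\omega^j,\qquad|\omega_k^j|_{\omega^{j+1}}\lesssim\kappa^{1/2}\qquad(0\le j<i,\ 2\le k\le m),\label{e:I4}
\end{align}
and
\begin{equation}\label{e:I5}
\begin{aligned}
\sum_{k\le m}\omega_k^2+E\equiv{}&Q_h(v_i,W_i)+\rho_i^2+\alpha_i^2+\sum_{k=3}^m(\omega_k^i)^2+E_i\\
&+\sum_{i-T<j<i}F_j+\sum_{-1\le j<i}R_j .
\end{aligned}
\end{equation}
Here $F_j$ and $R_j$ are the errors produced by Proposition \ref{p:step} in Steps 1 and 3 below, with the convention $F_j=0$ for $j<0$.

We record two consequences. By \eqref{e:I4} we have $\omega^j\lesssim\kappa\omega^{j+1}$ and $\tilde\omega^j\lesssim\kappa\tilde\omega^{j+1}$. Since $\Lambda\ge\kappa^2/\sigma$, it follows that
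\begin{equation}\label{e:chain}
(\omega^j,\nu_j)\prec(\omega^{j+1},\nu_{j+1}),\qquad(\tilde\omega^j,\mu_j/\sigma)\prec(\tilde\omega^{j+1},\mu_{j+1}).
\end{equation}
Moreover, the scales $(\omega^i,\nu_i)$ and $(\tilde\omega^i,\mu_i)$ are admissible. For $\omega^i_2$ this is \eqref{e:I1}. The forms $\rho_i$ and $\omega_k^i$, $k\ne2$, are multiples of the given forms by constants at most $1$, so \eqref{e:start}, \eqref{e:chain} and \eqref{e:mono} apply to them. Finally, for $k\ge2$, \eqref{e:two} and \eqref{e:change} give
\[
\nabla\tilde\omega_k^i\in t\nu_iS(\omega^i,\nu_i)\subset t^{-1}\nu_iS(\tilde\omega^i,\mu_i)\subset\mu_iS(\tilde\omega^i,\mu_i).
\]

\textbf{Step 1: The case $i=0$.} We first clear the row of $\omega_1$ in $E$. Let
\[
\hat\omega=(\omega_1,\sigma^2\omega_2,\dots,\sigma^2\omega_d),\qquad\hat\nu=\sigma^{-4}\nu .
\]
Then $(\omega,\nu)\prec(\hat\omega,\hat\nu)$. So the scale $(\hat\omega,\hat\nu)$ is admissible and $h\in\hat\nu S(\hat\omega,\hat\nu)$. The tensor $Y=\Pi E-\Pi'E$ is a combination of the tensors $\omega_1\odot\omega_k$ with coefficients in $\sigma^3S(\omega,\nu)$. Hence $Y-\rho_0^2\in\sigma S(\hat\omega,\hat\nu)$, and Proposition \ref{p:step} gives
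\[
\omega_1^2+Y-\rho_0^2=Q_h(v_0,W_0)+F+R_{-1}.
\]
Set $E_0=\Pi'E+\Pi F$. Then \eqref{e:I5} holds for $i=0$.

For covariant tensors we have $S(\hat\omega,\hat\nu/\sigma)\subset S(\omega,\kappa\nu)$. Thus $h+\nabla^2v_0\in\kappa\nu S(\omega,\kappa\nu)$, and \eqref{e:start} gives \eqref{e:I2}. It also gives \eqref{e:I1}. Since $F(X_1,\cdot)=0$, the tensor $E_0$ is a combination of the tensors $\omega_k\otimes\omega_l$, $2\le k,l\le m$, with coefficients in $\sigma^3S(\omega,\kappa\nu)$. These forms $\omega_k$ belong to $\sigma^{-1}S(\omega^0,\nu_0)$, and \eqref{e:I3} follows.

\textbf{Step 2: Absorbing a stage of rank $m-1$.} Assume that the induction hypotheses hold for some $i<N$, and let $c=(1-\sigma^2)^{1/2}$. Apply Proposition \ref{p:rank} of rank $m-1$ in the scale $(\omega^i,\nu_i)$, with $\omega_2^i,\dots,\omega_m^i$ as the first $m-1$ forms. We use the trivial line bundle and the data
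\[
\bar E_i=E_i-\kappa^{-1}\sum_{k=3}^m(\omega_k^i)^2,\qquad\bar h_i=c\sym\nabla\alpha_i .
\]
The hypotheses hold by \eqref{e:I1} and \eqref{e:I3}. We obtain $\psi_i$ and $w_i$, and we define
\[
G_i=\sum_{k=2}^m(\omega_k^i)^2+\bar E_i-Q_{\bar h_i}(\psi_i,w_i),\qquad\alpha_{i+1}=c\alpha_i+\Pi'\nabla\psi_i .
\]

By \eqref{e:rank2}, $\Pi'\nabla\psi_i=\sum_{k=2}^mq_k\omega_k^i$ with $|q_k|\lesssim1$. Therefore
\[
\omega_2^{i+1}=(c+\sigma q_2)\,\omega_2^i+\sigma\sum_{k=3}^mq_k\omega_k^i,
\]
and $c+\sigma q_2\in[1/2,2]$ for large $\kappa$. So $\omega^{i+1}$ is a coframe, and \eqref{e:I4} holds for $j=i$. In particular, the output coframe of Proposition \ref{p:rank} satisfies $(\omega^i)'\lesssim\omega^{i+1}$. Now \eqref{e:rank1} and \eqref{e:rank2} give
\begin{equation}\label{e:lower}
\Pi'G_i\in\sigma^3S(\omega^{i+1},\nu_{i+1}),\qquad\nabla^2\psi_i\in\nu_{i+1}S(\omega^{i+1},\nu_{i+1}).
\end{equation}
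Since $|\nabla\psi_i|_{\omega^{i+1}}\lesssim\kappa$, we also have $\nabla\psi_i\in\kappa S(\omega^{i+1},\nu_{i+1})$.

To prove \eqref{e:I1} for $i+1$, regard $\Pi'$ as the tensor $\sum_{k=2}^m\omega_k\otimes X_k\in S(\omega,\nu)$. We have $\omega^{i+1}\lesssim\omega\lesssim b\,\omega^{i+1}$ with $b=\kappa^{i+2}\tau^{-1}$, and $b^2\nu\le\kappa^{-1}\nu_{i+1}$. The tensor $\nabla^s\Pi'$ has $s+1$ covariant slots, each costing a factor $b$, and one contravariant slot, which costs nothing. Hence, for $s\ge1$,
\[
|\nabla^s\Pi'|_{\omega^{i+1}}\lesssim b^{s+1}\nu^s\le(b^2\nu)^s\le\kappa^{-1}\nu_{i+1}^s .
\]
Also $|\Pi'|_{\omega^{i+1}}\lesssim1$, since $\Pi'$ is a coordinate projection in this coframe. It follows that
\[
\nabla\alpha_{i+1}=c\nabla\alpha_i+(\nabla\Pi')\nabla\psi_i+\Pi'\nabla^2\psi_i\in\nu_{i+1}S(\omega^{i+1},\nu_{i+1}),
\]
where we used \eqref{e:chain} for the first term. This is \eqref{e:I1} for $i+1$.

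Finally, write $\alpha_i^2=(c\alpha_i)^2+(\omega_2^i)^2$ and apply \eqref{e:absorb} to $c\alpha_i$. We get
\begin{equation}\label{e:id1}
\begin{aligned}
\alpha_i^2+\sum_{k=3}^m(\omega_k^i)^2+E_i={}&\alpha_{i+1}^2+\sum_{k=3}^m(\omega_k^{i+1})^2\\
&+2\sym\nabla(w_i-c\psi_i\alpha_i)+Z_i,
\end{aligned}
\end{equation}
where $Z_i=G_i+(c\alpha_i+\nabla\psi_i)^2-\alpha_{i+1}^2$. By the definition of $\alpha_{i+1}$, we have $\Pi'Z_i=\Pi'G_i$. By \eqref{e:rank3}, the fields $\nabla\psi_i$, $\nabla w_i$, $\psi_i\bar h_i$, $\alpha_i$ and $\alpha_{i+1}$ all lie in $\kappa^{2A}S(\omega^i,\kappa^A\nu_i)$. Hence
\begin{equation}\label{e:rough}
Z_i\in\kappa^{4A}S(\omega^i,\kappa^{4A}\nu_i).
\end{equation}

\textbf{Step 3: Removing the first row.} The part of $\Pi Z_i$ not controlled by \eqref{e:lower} is
\[
Y_i=\Pi Z_i-\Pi'Z_i=\sum_{k\le m}y_k\,\omega_1^i\odot\omega_k^i .
\]
By \eqref{e:rough}, \eqref{e:two} and \eqref{e:change}, we have $y_k\in\kappa^{4A}S(\tilde\omega^i,\mu_i)$. Moreover $\omega_1^i=\tau\tilde\omega_1^i$ and $\omega_k^i\in t^{-1}S(\tilde\omega^i,\mu_i)$. Since $\kappa^{4A}\tau/t=\kappa^{-1}$, we conclude that
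\[
Y_i-\rho_{i+1}^2\in\kappa^{-1}S(\tilde\omega^i,\mu_i).
\]
In view of \eqref{e:I2}, Proposition \ref{p:step} applies in the scale $(\tilde\omega^i,\mu_i)$. It gives
\begin{equation}\label{e:id2}
\rho_i^2+Y_i-\rho_{i+1}^2=Q_{h+\nabla^2v_i}(\phi_i,\tilde w_i)+F_i+R_i .
\end{equation}
Define
\begin{gather*}
v_{i+1}=v_i+\phi_i,\qquad W_{i+1}=W_i+\tilde w_i-\phi_i\nabla v_i+w_i-c\psi_i\alpha_i,\\
E_{i+1}=\Pi'G_i+\Pi F_{i+1-T}.
\end{gather*}
Then \eqref{e:id1}, \eqref{e:id2} and \eqref{e:compose} give \eqref{e:I5} for $i+1$. Since $\nabla^2\phi_i\in(\mu_i/\sigma)S(\tilde\omega^i,\mu_i/\sigma)$, the second relation in \eqref{e:chain} gives \eqref{e:I2} for $i+1$.

\textbf{Step 4: The delay.} We claim that, whenever $\omega^p$ has been constructed,
\begin{equation}\label{e:delay}
\Pi F_j\in\sigma^3S(\omega^p,\nu_{j+T})\qquad\text{for }0\le j<p\le j+T .
\end{equation}
Since $F_j$ has no first row,
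\[
\Pi F_j=\sum_{k,l=2}^mf_{kl}\,\omega_k^j\otimes\omega_l^j,\qquad f_{kl}\in t^2S(\tilde\omega^j,\mu_j/\sigma).
\]
We have $\tilde\omega^j\lesssim\tau^{-1}\kappa^T\omega^p$, and by the choice of $T$,
\[
\tau^{-1}\kappa^T\mu_j/\sigma=\kappa^{2T+8A+2+\eta}\nu_j\le\kappa^{2T+7\eta T}\nu_j=\nu_{j+T}.
\]
So \eqref{e:change} gives $f_{kl}\in t^2S(\omega^p,\nu_{j+T})$.

For $2\le k\le m$, iterating \eqref{e:I4} within $\spn(\omega_2,\dots,\omega_m)$ gives $|\omega_k^j|_{\omega^p}\lesssim\kappa^{T/2}$. By \eqref{e:chain} we also have $\nabla\omega_k^j\in\nu_pS(\omega^p,\nu_p)$. Thus $\omega_k^j\in\kappa^{T/2}S(\omega^p,\nu_p)$. Since $t^2\kappa^T=\kappa^{-1}\le\sigma^3$, the claim follows.

Taking $p=i+1$ and $j=p-T$ in \eqref{e:delay}, and using \eqref{e:lower}, we obtain \eqref{e:I3} for $i+1$. This completes the induction.

\textbf{Step 5: Conclusion.} Set $\alpha=\alpha_N$, $v=v_N$, $W=W_N$ and
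\[
E^*=E_N+\sum_{N-T<j<N}\Pi F_j+\sum_{-1\le j<N}R_j .
\]
Then \eqref{e:I5} becomes \eqref{e:sub1}.

We have $\omega^N\lesssim\omega^*$, $\tilde\omega^N\lesssim\omega^*$ and $\nu_N\le\mu_N\le\nu^*$. So \eqref{e:I1}, \eqref{e:start} and \eqref{e:chain} show that $(\omega^*,\nu^*)$ is admissible, and \eqref{e:I2} gives the second part of \eqref{e:sub2}. By \eqref{e:I3} and \eqref{e:delay}, the tensor $E_N$ and the waiting errors $\Pi F_j$ lie in $\sigma^3S(\omega^*,\nu^*)$. Each $R_j$ lies in $\sigma^JS$ for a scale which precedes $(\omega^*,\nu^*)$ and has frequency at least $\nu$. By \eqref{e:mono} and the choice of $J$,
\[
R_j\in\sigma^J(\nu^*/\nu)\,S(\omega^*,\nu^*)\subset\sigma^3S(\omega^*,\nu^*).
\]
This proves \eqref{e:sub2}.

All the coframes $\hat\omega$, $\omega^i$, $\tilde\omega^i$ are $\lesssim\omega$. Hence $|\nabla v_0|_\omega$, $|\nabla\phi_i|_\omega$ and $|\Pi'\nabla\psi_i|_\omega$ are $\lesssim1$, and so are $|\nabla v|_\omega$ and $|\alpha|_\omega$. All frequencies used lie between $\nu$ and $\kappa^{C}\nu$ for some $C=C(d,m,\eta,N)$. The last part of \eqref{e:sub3} therefore follows from the definitions of $v_i$ and $W_i$, from \eqref{e:rank3} and from Proposition \ref{p:step}.
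\end{proof}

\subsection{Proof of Proposition \ref{p:rank}}
For $m=1$ apply Proposition \ref{p:step} with $\sigma^J\kappa^2\le\sigma^3$. We have $\Pi F=0$, $\omega\lesssim\kappa\omega'$ and $(\omega,\nu/\sigma)\prec(\omega',\nu')$. This gives \eqref{e:rank1}--\eqref{e:rank3} with $A=1$.

Let $m\ge2$, and assume the proposition for the rank $m-1$ and all values of $\eta$. Denote the parameters for which we must prove it by $\bar\eta$, $\bar\kappa$ and $\bar\sigma=\bar\kappa^{-\bar\eta}$. Since
\[
q:=\frac{2+7\bar\eta}{1+3\bar\eta}>2,
\]
we can choose $\eta\le1/10$ with $2+7\eta<q$. Let $B$ be given by Lemma \ref{l:sub}. Then choose $N$ so large that
\begin{equation}\label{e:N}
B+(2+7\eta)N\le q(N-1),\qquad\frac{\bar\eta\,N(N-1)}{1+3\bar\eta}\ge3\eta .
\end{equation}
Define $\kappa$ by $\kappa^{N(N-1)}=\bar\kappa^{1+3\bar\eta}$. The second inequality in \eqref{e:N} says that $\bar\sigma\le\sigma^3$, so Lemma \ref{l:sub} applies to the given data.

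We apply the lemma $N$ times, each time with this $N$. After each application we replace $E$ by $E^*$ and $h$ by $h+\nabla^2v$, and we \emph{exchange the first two forms} of $\omega^*$. Let $(\omega^{(p)},\nu^{(p)})$ be the scale after $p$ applications. The projection $\Pi$ never changes, and $\omega_k^{(p)}=\kappa^{-pN}\omega_k$ for $k>m$. We claim that
\begin{equation}\label{e:decay}
|\omega_1^{(p)}|_\omega\lesssim\kappa^{-(p-1)N/2},\qquad|\omega_k^{(p)}|_\omega\lesssim\kappa^{-pN/2}\quad(2\le k\le m).
\end{equation}
This is clear for $p=0$ and for $k\ge3$. The form $\omega_1^{(p+1)}$ is a combination of $\omega_2^{(p)},\dots,\omega_m^{(p)}$ with bounded coefficients, and $\omega_2^{(p+1)}=\kappa^{-N-1}\omega_1^{(p)}$. So \eqref{e:decay} follows by induction. In particular $\omega^{(p)}\lesssim\omega$ for all $p$.

Combining the $N$ pairs $(v,W)$ by \eqref{e:compose}, we obtain $\psi$ and $w$ with
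\begin{gather*}
\Pi\Big(\sum_{k\le m}\omega_k^2+E-Q_h(\psi,w)\Big)\in S(\omega^{(N)},\nu^{(N)}),\\
h+\nabla^2\psi\in\nu^{(N)}S(\omega^{(N)},\nu^{(N)}).
\end{gather*}
Let $(\omega',\nu')$ be the scale in the statement, formed with $\bar\kappa$ and $\bar\eta$. For $k\le m$, the form $\omega_k^{(N)}$ lies in $\spn(\omega_1,\dots,\omega_m)$, and by \eqref{e:decay} it has size
\[
|\omega_k^{(N)}|_\omega\lesssim\kappa^{-N(N-1)/2}=\bar\kappa^{-1/2}\bar\sigma^{3/2}.
\]
For $k>m$ we use $\kappa^{-N^2}\le\bar\kappa^{-1}\bar\sigma^3$. Together these give $\omega^{(N)}\lesssim\bar\sigma^{3/2}\omega'$. By the first inequality in \eqref{e:N},
\[
\nu^{(N)}=\kappa^{N(B+(2+7\eta)N)}\nu\le\kappa^{qN(N-1)}\nu=\bar\kappa^{2+7\bar\eta}\nu=\nu' .
\]
Now \eqref{e:change} gives \eqref{e:rank1}, and also $h+\nabla^2\psi\in\nu'S(\omega',\nu')$. Since $(\omega,\nu)\prec(\omega',\nu')$, the tensor $h$ lies in the same class, and hence so does $\nabla^2\psi$. The bound $|\nabla\psi|_\omega\lesssim1$ and \eqref{e:rank3} follow from \eqref{e:sub3}, because $\omega^{(p)}\lesssim\omega$ and $\kappa$ is a fixed power of $\bar\kappa$. \qed

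\subsection{The stage for immersions}
We first restate the case $m=d$ in Euclidean norms.

\begin{corollary}\label{c:flat}
Let $U\subset\R^d$ be bounded and open, and let $\nu>0$. Suppose that the symmetric tensors $E$ and $h$ satisfy $|\nabla^sE|\le C_s\sigma\nu^s$ and $|\nabla^sh|\le C_s\nu^{s+1}$ on $U$ for all $s\ge0$. Then there are $\psi$ and $w$ such that, wherever $\dist(\cdot,\partial U)>1/\nu$,
\begin{gather*}
|e+E-Q_h(\psi,w)|\lesssim\sigma^3\kappa^{-1},\qquad|\nabla^2\psi|\lesssim\kappa\sigma^{-7}\nu,\\
|\nabla^s\psi|+|\nabla^sw|\le C(\kappa)\,\nu^{s-1}\qquad(s=0,1,2).
\end{gather*}
\end{corollary}

\begin{proof}
Let $\Delta$ be a regularized distance to $\partial U$ \cite[Chapter VI, Theorem 2]{Stein}. It is smooth on $U$ and satisfies $c_1\dist\le\Delta\le c_2\dist$ and $|\nabla^s\Delta|\le C_s\dist^{1-s}$, with constants independent of $U$. Choose a smooth $\Phi\ge1$ on $(0,\infty)$ with $\Phi(y)=1$ for $y\ge c_1$ and $\Phi(y)=1/y$ for small $y$. Set $f=\Phi(\nu\Delta)$.

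Then $|\nabla^sf|\lesssim f(\nu f)^s$, and $f^2e$ is complete. So $\omega_k=f\,dx_k$ defines an admissible scale $(\omega,\nu)$. Since $f\ge1$, we have $E\in\sigma S(\omega,\nu)$ and $h\in\nu S(\omega,\nu)$. Apply Proposition \ref{p:rank} with $m=d$, and note that $f=1$ on the set in question.
\end{proof}

The exponents in the two main estimates do not depend on $d$. We can therefore treat a manifold by embedding it in some $\R^d$ and restricting.

Let $M_0$ be a compact $n$-manifold that contains $M$ in its interior, with $M_0=M$ if $M$ is closed. Assume that $g$ has been extended to a $C^{0,\beta}$ metric on $M_0$. Embed $M_0$ smoothly in $\R^d$. Let $e_M$ be the induced metric, which we use for norms and Hessians on $M_0$. Put
\[
M_r=\{x\in M_0:\dist(x,M)<r\},
\]
with the distance of $\R^d$. Fix $r_0>0$ so small that the nearest point projection $\pi$ onto $M_0$ is smooth, with bounded derivatives, on the $2r_0$-neighbourhood of $M$ in $\R^d$.

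\begin{proposition}[Stage]\label{p:stage}
For $0<\eta\le1/10$ and all sufficiently large $\kappa$ there are $\delta_*>0$ and $C_*\ge1$, depending on $M_0$, $g$, $r_0$, $\eta$ and $\kappa$, with the following property. Let $r_0/2\le r\le r_0$, $0<\delta\le\delta_*$ and $\lambda^\beta\delta\ge C_*$. Let $u\in C^2(M_r,\R^{n+1})$ satisfy
\begin{equation}\label{e:hyp}
\|g-u^\sharp e-\delta e_M\|_0\le\sigma\delta,\qquad\|\nabla^2u\|_0\le\delta^{1/2}\lambda .
\end{equation}
Then there is $\hat u\in C^2(M_{r-1/\lambda},\R^{n+1})$ which satisfies \eqref{e:hyp} with $\delta$ and $\lambda$ replaced by
\[
\hat\delta=\kappa^{-1}\delta,\qquad\hat\lambda=\kappa^{3/2}\sigma^{-9}\lambda,
\]
and such that $\lambda\|\hat u-u\|_0+\|\nabla(\hat u-u)\|_0\le C_*\delta^{1/2}$.
\end{proposition}

\begin{proof}
Note that $\delta^{1/2}\lambda\ge1$. For small $\delta_*$ the metric $u^\sharp e$ is uniformly comparable to $e_M$.

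\textbf{Step 0: Mollification.} Let $\ell=\sigma/\lambda$, and let $U$ be the $2\ell$-neighbourhood of $M_{r-1/\lambda}$ in $\R^d$. For large $\kappa$, the map $\bar u=(u\circ\pi)*\varphi_\ell$ is defined on the $4\ell$-neighbourhood of $M_{r-1/\lambda}$, which contains $U$ and $\pi(U)$. By Lemma \ref{l:moll},
\begin{gather*}
\lambda|\bar u-u|+|\nabla(\bar u-u)|\lesssim\delta^{1/2}\quad\text{on }\pi(U),\\
|\nabla^{s+2}\bar u|\lesssim\delta^{1/2}\lambda\ell^{-s}\quad(s\ge0).
\end{gather*}
In particular, the restriction of $\bar u$ to $\pi(U)$ is uniformly an immersion. Let $\mathcal L$ be the pullback by $\pi$ of its normal bundle. Let $\zeta$ be a local unit normal and $\mathrm{II}=\langle\nabla^2\bar u,\zeta\rangle$ the second fundamental form. On $U$ define
\[
h=\delta^{-1/2}\pi^\sharp\mathrm{II},\qquad
E=\delta^{-1}\Big[\big(\pi^\sharp(g-\delta e_M)\big)*\varphi_\ell-\bar u^\sharp e\Big]-\kappa^{-1}e .
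\]
The chain rule gives $|\nabla^sh|\lesssim\lambda\ell^{-s}$. By \eqref{e:hyp} and the commutator estimate in Lemma \ref{l:moll},
\[
|\nabla^sE|\lesssim(\sigma+\ell^2\lambda^2+\kappa^{-1})\ell^{-s}\lesssim\sigma\ell^{-s}.
\]
On vectors tangent to $M_0$ we have
\begin{equation}\label{e:defect}
\delta(e+E)=g-\bar u^\sharp e-\hat\delta e_M+O(\ell^\beta).
\end{equation}

\textbf{Step 1: Perturbation.} Apply Corollary \ref{c:flat} with $\nu=1/\ell$. Its conclusions hold on $M_{r-1/\lambda}$, where we work from now on. Let $V$ be the tangent field along $\bar u$ with $\langle V,\nabla\bar u\rangle=w$ on $TM_0$, and set
\[
\hat u=\bar u+\delta^{1/2}\psi\zeta+\delta V .
\]
The normal field $\psi\zeta$ does not depend on the sign of $\zeta$. Write $O_\kappa$ for bounds whose constants may depend on $\kappa$. We have
\begin{gather*}
|\nabla\zeta|\lesssim\delta^{1/2}\lambda,\qquad|\nabla^2\zeta|\lesssim\delta^{1/2}\lambda\ell^{-1},\\
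|\nabla^s\psi|+|\nabla^sV|=O_\kappa(\lambda^{s-1})\quad(s=0,1,2).
\end{gather*}
This gives the bounds on $\hat u-u$, as well as
\[
\nabla(\hat u-\bar u)=\delta^{1/2}\zeta\otimes\nabla\psi+O_\kappa(\delta).
\]

The covariant derivatives of $w$ and of $\nabla\psi$ on $M_0$ differ from the restrictions of the flat ones by $O(|w|)$ and $O(|\nabla\psi|)$ respectively. Using $\lambda^{-1}\le\delta^{1/2}$, we find
\begin{align*}
2\sym\langle\nabla\bar u,\nabla(\psi\zeta)\rangle&=-2\delta^{1/2}\psi h,\\
2\sym\langle\nabla\bar u,\nabla V\rangle&=2\sym\nabla w-2\langle\nabla^2\bar u,V\rangle+O(|w|)=2\sym\nabla w+O_\kappa(\delta^{1/2}).
\end{align*}
Consequently $\hat u^\sharp e=\bar u^\sharp e+\delta Q_h(\psi,w)+O_\kappa(\delta^{3/2})$ on $TM_0$. Together with \eqref{e:defect} and Corollary \ref{c:flat}, this yields
\begin{align*}
|g-\hat u^\sharp e-\hat\delta e_M|&\le C\sigma^3\hat\delta+C\lambda^{-\beta}+C(\kappa)\delta^{3/2},\\
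|\nabla^2\hat u|&\le C\kappa\sigma^{-8}\delta^{1/2}\lambda+C(\kappa)\delta\lambda,
\end{align*}
with $C$ independent of $\kappa$. We choose first $\kappa$ large, and then $\delta_*$ small and $C_*$ large. The right-hand sides are then at most $\sigma\hat\delta$ and $\kappa\sigma^{-9}\delta^{1/2}\lambda=\hat\delta^{1/2}\hat\lambda$ respectively.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Initial short immersion}
After multiplying $\underline u$ by a constant slightly less than $1$ and smoothing it, we may assume that it is smooth and strictly short. Extend $g$ and $\underline u$ across $\partial M$. If the collar is thin enough, $\underline u$ is a strictly short immersion of $M_0$, and an embedding if it was one on $M$.

Fix $\theta'$ and $\eta\le1/10$ with
\[
\theta<\theta'<\min\Big\{\frac13,\frac\beta2\Big\},\qquad\frac32+9\eta\le\frac1{2\theta'} .
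\]
Fix $\kappa$ for which Proposition \ref{p:stage} holds, and let $\delta_*$ and $C_*$ be its constants.

We use the classical Nash--Kuiper theorem \cite{Nash,Kuiper} in the following form. For a smooth metric on a compact $n$-manifold, possibly with boundary, every smooth strictly short immersion (embedding) into $\R^{n+1}$ is a uniform limit of $C^1$ isometric immersions (embeddings).

Let $\delta_0\le\delta_*$ be so small that $\underline u$ is strictly short for $g-2\delta_0e_M$. Apply the theorem to a smooth metric within $\sigma\delta_0/2$ of $g-\delta_0e_M$, and approximate the result in $C^1$ by a smooth map $u_0$. We obtain
\[
\|u_0-\underline u\|_0<\varepsilon/2,\qquad\|g-u_0^\sharp e-\delta_0e_M\|_0\le\sigma\delta_0,
\]
and $u_0$ is an embedding if $\underline u$ is.

\subsection{Iteration}
Set
\[
\delta_q=\delta_0\kappa^{-q},\qquad\lambda_q=\lambda_0\kappa^{q/(2\theta')},\qquad r_{q+1}=r_q-\lambda_q^{-1}.
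\]
Having fixed $u_0$, we choose $\lambda_0$ so large that
\[
\|\nabla^2u_0\|_0\le\delta_0^{1/2}\lambda_0,\qquad\lambda_0^\beta\delta_0\ge C_*,\qquad\sum_q\lambda_q^{-1}\le r_0/2 .
\]
Since $\beta>2\theta'$, we have $\lambda_q^\beta\delta_q\ge C_*$ for all $q$. Also $\lambda_{q+1}\ge\kappa^{3/2}\sigma^{-9}\lambda_q$. Proposition \ref{p:stage} therefore produces maps $u_q$ on $M_{r_q}\supset M_{r_0/2}$ which satisfy \eqref{e:hyp} with $\delta_q$ and $\lambda_q$, and
\begin{equation}\label{e:increments}
\lambda_q\|u_{q+1}-u_q\|_0+\|\nabla(u_{q+1}-u_q)\|_0\le C_*\delta_q^{1/2}.
\end{equation}

\subsection{Convergence}
By \eqref{e:hyp}, \eqref{e:increments} and interpolation,
\[
\|u_{q+1}-u_q\|_{C^{1,\theta}(M)}\le C\delta_q^{1/2}\lambda_q^\theta=C\delta_0^{1/2}\lambda_0^\theta\,\kappa^{-\frac q2(1-\theta/\theta')} .
\]
So $u_q$ converges in $C^{1,\theta}(M)$ to a map $u$, and $u^\sharp e=g$ by \eqref{e:hyp}. Summing \eqref{e:increments}, we get on $M_{r_0/2}$
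\[
\|u-u_0\|_0\le C\delta_0^{1/2}\lambda_0^{-1},\qquad\|\nabla(u-u_0)\|_0\le C\delta_0^{1/2},
\]
with $C$ independent of $\delta_0$ and $\lambda_0$. For large $\lambda_0$ this gives $\|u-\underline u\|_0<\varepsilon$.

Suppose finally that $u_0$ is an embedding. Since $u_0^\sharp e\ge g/2$ for small $\delta_0$, we may choose $\delta_0$ at the outset so that
\[
|\nabla(u-u_0)(X)|\le\tfrac12|\nabla u_0(X)|\quad\text{for all tangent vectors }X .
\]
As $\nabla u_0$ is uniformly continuous, there is $\varrho>0$, independent of $\lambda_0$, such that $u(x)\ne u(y)$ for all $x,y\in M$ with $0<\dist(x,y)<\varrho$. On the remaining pairs of distinct points, $|u_0(x)-u_0(y)|$ has a positive lower bound. Taking $\lambda_0$ larger makes $u$ separate these pairs as well. Hence $u$ is an embedding. \qed

\appendix
\section{Mollification and interpolation}

Let $\varphi_\ell$ be a standard radial mollifier supported in the ball of radius $\ell$. The following estimates are proved in \cite{CDS}. The norms on the right are taken on the $\ell$-neighbourhood of the set used on the left.

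\begin{lemma}\label{l:moll}
For integers $s\ge0$ and for $0<\beta\le1$,
\begin{align*}
\|\nabla^s(f*\varphi_\ell)\|_0&\le C_s\ell^{-s}\|f\|_0,\\
\|f-f*\varphi_\ell\|_0&\le C\min\{\ell^\beta[f]_{0,\beta},\ \ell^2\|\nabla^2f\|_0\},\\
\big\|\nabla^s\big((f_1f_2)*\varphi_\ell-(f_1*\varphi_\ell)(f_2*\varphi_\ell)\big)\big\|_0&\le C_s\ell^{2-s}\|\nabla f_1\|_0\|\nabla f_2\|_0 .
\end{align*}
\end{lemma}

We also use the interpolation inequality $\|f\|_{C^{1,\theta}}\le C\|f\|_{C^1}^{1-\theta}\|f\|_{C^2}^\theta$ on the compact manifold $M$.

\end{document}
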